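\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\allowdisplaybreaks
\def\eps{\varepsilon}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\R{\mathbb{R}}
\def\d{\mathrm{d}}
\def\cE{\mathcal{E}}
\def\cN{\mathcal{N}}
\def\cR{\mathcal{R}}
\def\cS{\mathcal{S}}
\def\cZ{\mathcal{Z}}
\def\sv{\mathsf{v}}
\def\op{\mathrm{op}}
\def\id{\mathrm{id}}
\def\tr{\operatorname{tr}}
\def\diag{\operatorname{diag}}
\def\sech{\operatorname{sech}}
\def\sign{\operatorname{sign}}
\def\Var{\operatorname{Var}}
\def\Law{\operatorname{Law}}
\def\DKL{D_{\mathrm{KL}}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
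\numberwithin{equation}{section}

\begin{document}

\title[The glass transition with and without disorder]{The dynamical glass transition of the orthogonally-invariant SK model and of its deterministic counterparts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Glauber dynamics for the Ising measure $\mu_\beta(\sigma)\propto\exp(\frac\beta2\sigma^\top J\sigma)$, where $J$ either has Haar-distributed eigenvectors or is a deterministic delocalized matrix such as the sine transform. We prove the glass transition predicted for these models by Marinari, Parisi, and Ritort, and identify its location $\beta_d$ through a scalar equation involving the R-transform of the spectrum.

For Haar eigenvectors, we compute the long-time autocorrelation of every locally stationary distribution from the law of its local fields. When $\beta<\beta_d$, simulated annealing with any superlinear number of spin updates comes within relative entropy $o(n)$ of $\mu_\beta$, and the equilibrium autocorrelation decays to zero. When $\beta\geq\beta_d$, no ergodic state exists: from every initial condition, the autocorrelation averaged over long waiting times stays above an explicit positive constant. For eigenvalues $\pm1$, these results cover all temperatures, and $\beta_d$ lies strictly inside the phase where the free energy is analytic.

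The same transition, at the same $\beta_d$, occurs in the deterministic models started from a random configuration. For the Walsh--Hadamard matrix, slow cooling follows a supercooled liquid past a static phase transition and then freezes at $\beta_d$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $J\in\R^{n\times n}$ be symmetric, and consider the Ising measure
\begin{equation}\label{eq:gibbs}
\mu_\beta(\sigma)=\frac{1}{\cZ_\beta}e^{\beta H(\sigma)},\qquad H(\sigma)=\frac12\sigma^\top J\sigma,\qquad \sigma\in\{\pm1\}^n.
\end{equation}
Glauber dynamics resamples each spin, at rate one, from its conditional law given the other spins. We ask at which temperature these dynamics stop relaxing.

Marinari, Parisi, and Ritort \cite{MPR} gave an answer for the discrete sine transform, and it became a standard example of a glass without disorder. They replaced $J$ by a matrix with the same eigenvalues $\pm1$ and Haar eigenvectors, the \emph{random orthogonal model} (ROM), and compared replica computations with simulations. In their picture, both models follow one analytic ``liquid'' branch under cooling, and both freeze abruptly at $\beta_d\approx7.5$. The free energy of the ROM has no singularity there. The deterministic model may have a crystalline phase, but the dynamics do not find it.

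Fan, Misiakiewicz, Wang, and Wen \cite{FMWW} recently derived the dynamical mean-field limit of Langevin dynamics for such couplings, and analyzed it under an assumption of rapid mixing. For Ising spins, this gives the free energy of both random and deterministic models when $\|\beta J\|_\op<1/2$. In the ROM this is the range $\beta<1/2$, far from the glass transition. Here we prove the transition itself, in zero external field and for a general spectral law. There are three main results.
\begin{enumerate}[1.]
\item For Haar eigenvectors, we describe all distributions that are approximately stationary for Glauber dynamics. This class includes the Gibbs measure and the late-time state of any run. The long-time autocorrelation $q$ of such a state is an explicit function of the empirical law of its local fields. Either $q$ is bounded away from zero, or that law is one specific Gaussian (Theorem \ref{thm:states}).
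\item We show that the transition occurs at the first $\beta$ for which
\begin{equation}\label{eq:fp}
s=\beta\cR_\Lambda(\beta)-\beta\cR_\Lambda\big(\beta\,\sv(s)\big),\qquad \sv(s)=\E_{\xi\sim\cN(0,1)}\sech^2(s+\sqrt s\,\xi),
\end{equation}
has a positive solution, where $\cR_\Lambda$ is the R-transform of the spectral law. Before this point, slow cooling equilibrates and the equilibrium relaxes. From this point on, the dynamics freeze from \emph{every} initial condition (Theorem \ref{thm:transition}).
\item We show that deterministic delocalized matrices have the same transition (Theorem \ref{thm:det}). This holds even when their Gibbs measure is not described by the random model, as happens for the Walsh--Hadamard matrix (Corollary \ref{cor:walsh}).
\end{enumerate}

\subsection{Existing literature}

\emph{Dynamics.} A dynamical transition inside the replica-symmetric phase was predicted for $p$-spin models by Kirkpatrick and Thirumalai \cite{KT}. For orthogonally-invariant couplings, the predicted threshold is developed in \cite{MPR,CDL}, and the TAP equations are due to Parisi and Potters \cite{PP}. Equation \eqref{eq:fp} also appears in the recent physics analysis \cite{Kab} of a synchronous Monte Carlo method.

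The rigorous relaxation results that we know of for general spectral laws rest on conditions such as $\beta(\lambda_{\max}-\lambda_{\min})<1$ \cite{BB,EKZ,FMWW}. For the Gaussian SK model, whose transition is continuous, a spectral gap \cite{OAIgap} and efficient sampling \cite{DHMR} are now known for all $\beta<1$. For spherical $p$-spin models, closed equations for the correlation and response are analyzed in \cite{DGM,DS}, and simulated annealing is analyzed up to a stochastic localization threshold in \cite{HMRW}. Shattering and slow mixing in $p$-spin models are studied in \cite{EMS,KW}, among other works. On sparse graphs, Montanari and Semerjian \cite{MS} relate the equilibrium relaxation time to point-to-set correlations. We know of no earlier proof locating the transition in the ROM or in its deterministic versions.

\emph{Free energy.} High-temperature limits for orthogonally-invariant couplings were proved in \cite{BS,FW,FMWW}, and a variational formula at all temperatures is obtained in \cite{OAIpressure}. We do not use that formula. In the ROM, the free energy does not detect $\beta_d$ (Corollary \ref{cor:rom}).

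\emph{Universality.} Iterative algorithms behave in the same way on Haar matrices and on delocalized matrices with random signs \cite{DLS,DSL,WZF}. We use this to pass to deterministic couplings, following the strategy of \cite{FMWW}.

\subsection{Proof ideas}

We do not analyze dynamical mean-field equations. We work instead with locally stationary distributions, a notion studied by Liu, Mohanty, Raghavendra, Rajaraman, and Wu \cite{LMRRW}. Such a distribution satisfies an approximate integration-by-parts formula, which says that $\sigma-\tanh(\beta J\sigma)$ is a divergence. It is therefore nearly orthogonal to all functions that change slowly under the dynamics.

The main step is to iterate this formula. We run a message-passing iteration \emph{started at the configuration $\sigma$ itself}, producing fields $h^1=\beta J\sigma,h^2,h^3,\ldots$. The iteration is of the expectation-consistent, or vector-AMP, type \cite{OW,MaPing,RSF}. We prove by induction that $\sigma-\tanh h^k$ is a divergence for every $k$. This gives an upper bound on the long-time autocorrelation. It is a dense analogue of resampling a ball of radius $k$ in the argument of \cite{MS}. The matching lower bound holds because $h^k$ itself varies slowly when $k$ is large.

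The usual state evolution for message passing is not available, since $\sigma$ depends on $J$ in an unknown way. We replace it by two facts. First, a Haar-rotated matrix is asymptotically free from all diagonal matrices simultaneously. Second, the integration-by-parts formula is a Stein identity, which shows that $h^k$ is obtained from $h^1$ by removing an independent Gaussian component. So the law of $h^k$ is found by deconvolution. Stein's method was first applied to local fields in spin glasses by Chatterjee \cite{Cha}.

The resulting dichotomy shows that, for $\beta<\beta_d$, the liquid is isolated among locally stationary states. An entropy balance then shows that slow cooling cannot leave it. For $\beta\geq\beta_d$, an ergodic state would be forced to have the local fields of the liquid, and those fields force a positive autocorrelation. Hence no ergodic state exists.

\section{Main results}

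\subsection{Locally stationary states}

\begin{assumption}\label{as:haar}
$J=O\diag(\lambda_1,\ldots,\lambda_n)O^\top$, where $O$ is Haar distributed on the orthogonal group and the eigenvalues are deterministic and uniformly bounded. Their empirical law converges weakly to the law of a variable $\Lambda$ with $\E\Lambda=0$ and $\Var\Lambda>0$. Moreover $\max_i\lambda_i\to\lambda_+$, the top of the support of $\Lambda$.
\end{assumption}

Let $G_\beta(z)=\E(z-\beta\Lambda)^{-1}$ for $z>\beta\lambda_+$, and let $\bar\beta=\lim_{z\downarrow\lambda_+}G_1(z)\in(0,\infty]$. The R-transform is $\cR_\Lambda(x)=G_1^{-1}(x)-1/x$ for $x\in(0,\bar\beta)$, with $\cR_\Lambda(0)=0$. \emph{We take $\beta\in(0,\bar\beta)$ throughout.} For the SK model $\bar\beta=1$, and for the ROM $\bar\beta=\infty$. Define
\[
R_\beta(v)=\beta\cR_\Lambda(\beta v),\qquad A_\beta=R_\beta(1),\qquad \phi(\beta)=\log2+\frac12\int_0^\beta\cR_\Lambda(x)\,\d x,\qquad\gamma_s=\cN(s,s).
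\]
Here $\phi$ is the annealed free energy. Since $G_\beta(1+A_\beta)=1$, we have $A_\beta>\beta\lambda_+-1$. Thus
\[
q_0(\beta)=\inf\{q\in[0,1]:R_\beta(1-q)\leq\beta\lambda_+-1\}
\]
is positive, where we set $q_0=1$ if the set is empty.

\begin{definition}
Let $s_*(\beta)\geq0$ be the largest solution of \eqref{eq:fp}, and let $q_*(\beta)=1-\sv(s_*(\beta))$. The \emph{dynamical threshold} is $\beta_d=\inf\{\beta:s_*(\beta)>0\}$, with $\beta_d=\bar\beta$ if this set is empty.
\end{definition}

Lemma \ref{lem:scalar} shows that $\beta_d>0$, and that $q_*(\beta)>0$ exactly when $\beta\geq\beta_d$.

The conditional mean of $\sigma_j$ under $\mu_\beta$ is $\bar m_j(\sigma)=\tanh(\beta\sum_{l\neq j}J_{jl}\sigma_l)$. For a law $\nu$ on $\{\pm1\}^n$, set
\[
\eps_\beta(\nu)^2=\frac1n\sum_{j=1}^n\E_\nu\Big(\E_\nu[\sigma_j\mid(\sigma_l)_{l\neq j}]-\bar m_j\Big)^2,\qquad C_\nu(t)=\frac1n\E[\sigma_0\cdot\sigma_t],
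\]
where $(\sigma_t)_{t\geq0}$ is Glauber dynamics at inverse temperature $\beta$ with $\sigma_0\sim\nu$. These expectations are conditional on $J$. Sequences of laws $\nu_n$ may depend on $J$, and may be indexed by any infinite set of dimensions.

\begin{definition}
A sequence $(\nu_n)$ is \emph{locally stationary} if $\eps_\beta(\nu_n)\to0$. It has \emph{field law} $\pi$ if
\[
\pi_\sigma:=\frac1n\sum_{i=1}^n\delta_{\beta\sigma_i(J\sigma)_i}\to\pi\quad\text{weakly, in $\nu_n$-probability.}
\]
\end{definition}

Every locally stationary sequence can be conditioned, along a subsequence, to have a field law (Lemma \ref{lem:localize}).

\begin{theorem}\label{thm:states}
Suppose Assumption \ref{as:haar} holds. Almost surely, the following is true for every $\beta$ and every locally stationary sequence with a field law $\pi$. The recursion
\begin{equation}\label{eq:recursion}
a_1=0,\qquad\pi=\pi_k*\gamma_{a_k},\qquad v_k=\int\sech^2\d\pi_k,\qquad z_k=a_k+\frac1{v_k},\qquad a_{k+1}=z_k-\frac1{G_\beta(z_k)}
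\end{equation}
is well-defined, meaning that a probability law $\pi_k$ exists and $z_k>\beta\lambda_+$ at each step. The limit $q=\lim_k(1-v_k)$ exists, $a_k$ increases to $R_\beta(1-q)$, and:
\begin{enumerate}[(a)]
\item There is a function $\epsilon(t)\to0$ as $t\to\infty$, depending only on $(\Law(\Lambda),\beta,\pi)$, such that for all $t>0$,
\begin{equation}\label{eq:plateau}
q\leq\liminf_{n\to\infty}C_{\nu_n}(t)\leq\limsup_{n\to\infty}C_{\nu_n}(t)\leq q+\epsilon(t).
\end{equation}
\item If $\pi=\gamma_{A_\beta}$, then $q=q_*(\beta)$.
\item If $q>0$, then $R_\beta(1-q)\leq\beta\lambda_+-1$, so $q\geq q_0(\beta)$. If $q=0$, then $\pi=\gamma_{A_\beta}$ and $\beta<\beta_d$.
\end{enumerate}
\end{theorem}

\subsection{The glass transition}

A \emph{schedule} is a bounded, piecewise continuous function $b(t)\geq0$. \emph{Annealing} with this schedule means running Glauber dynamics at inverse temperature $b(t)$ from the uniform law. \emph{Linear annealing to $\beta$ in time $T$} uses $b(t)=\beta\min(t/T,1)$, and makes about $nT$ spin updates by time $T$. Writing $S$ for Shannon entropy, we measure the distance of a law from the liquid by
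\begin{equation}\label{eq:K}
K_\beta(\nu)=\phi(\beta)-\frac{S(\nu)+\beta\E_\nu H}n=\frac1n\DKL(\nu\|\mu_\beta)+\Big(\phi(\beta)-\frac1n\log\cZ_\beta\Big).
\end{equation}

\begin{theorem}\label{thm:transition}
Suppose Assumption \ref{as:haar} holds, and fix $\beta$. Then almost surely:
\begin{enumerate}[(a)]
\item Let $\beta\leq\beta_d$, let $T_n\to\infty$ at any rate, and let $\nu_n$ be the law at time $T_n$ of linear annealing to $\beta$ in time $T_n$. Then
\[
\frac1n\DKL(\nu_n\|\mu_\beta)\to0,\qquad\frac1n\log\cZ_\beta\to\phi(\beta).
\]
\item If $K_\beta(\nu_n)\to0$, then \eqref{eq:plateau} holds with $q=q_*(\beta)$. This applies to the laws in (a), and to $\nu_n=\mu_\beta$ whenever $\frac1n\log\cZ_\beta\to\phi(\beta)$. In particular, the equilibrium autocorrelation decays to zero when $\beta<\beta_d$.
\item Let $\beta\geq\beta_d$. For Glauber dynamics at $\beta$ with arbitrary initial laws, any $T_n\to\infty$, and every $t>0$,
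\[
\liminf_{n\to\infty}\frac1{T_n}\int_0^{T_n}\frac1n\E[\sigma_u\cdot\sigma_{u+t}]\,\d u\geq q_0(\beta)>0.
\]
\item Let $\beta>\beta_d$ lie outside a countable set determined by $\Law(\Lambda)$. Let $\nu_n$ be the law at time $T_n=o(\log n)$ of annealing with any uniformly bounded sequence of schedules. Then $\liminf_nK_\beta(\nu_n)>0$.
\end{enumerate}
\end{theorem}

Part (c) includes the Gibbs measure as an initial law, whether or not replica symmetry is broken. It also allows $T_n$ to be exponentially large.

\begin{corollary}\label{cor:rom}
For the ROM, where $\Lambda=\pm1$ with equal probability,
\[
6<\beta_d<8.5,\qquad q_0(\beta)=\frac\beta{2\beta-1}>\frac12\quad\text{for }\beta\geq\beta_d,
\]
and $\frac1n\log\cZ_\beta\to\phi(\beta)$ almost surely for all $\beta\leq9$. Thus the long-time equilibrium autocorrelation jumps from $0$ to above $1/2$ at a point where the free energy is analytic.
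\end{corollary}

The numerical values are $\beta_d\approx7.5$ and $q_*(\beta_d)\approx0.96$.

\subsection{Universality over the disorder}

We use the class of deterministic matrices considered in \cite{DLS,WZF,FMWW}.

\begin{assumption}\label{as:det}
$J$ is deterministic and symmetric, with bounded operator norm. Its spectral law converges weakly to $\Law(\Lambda)$, where $\E\Lambda=0$ and $\Var\Lambda>0$. For each $k\geq1$ and $\delta>0$, all entries of $J^k-\frac1n(\operatorname{Tr}J^k)I$ are smaller than $n^{-1/2+\delta}$ in absolute value for large $n$.
\end{assumption}

The sine transform and all normalized symmetric Hadamard matrices satisfy this assumption, with the spectral law of the ROM.

\begin{theorem}\label{thm:det}
Suppose Assumption \ref{as:det} holds. For annealing with any fixed schedule, the limits
\[
e(t)=\lim_{n\to\infty}\frac1n\E H(\sigma_t),\qquad C(t,s)=\lim_{n\to\infty}\frac1n\E[\sigma_t\cdot\sigma_s]
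\]
exist. Write $e_T,C_T$ for these limits under linear annealing to $\beta$ in time $T$.
\begin{enumerate}[(a)]
\item If $\beta\leq\beta_d$, then $\liminf_n\frac1n\log\cZ_\beta\geq\phi(\beta)$, and
\[
\lim_{T\to\infty}e_T(uT)=\tfrac12\cR_\Lambda(u\beta)\ \text{ for }u\in(0,1],\qquad\lim_{t\to\infty}\limsup_{T\to\infty}|C_T(T+t,T)-q_*(\beta)|=0.
\]
\item If $\beta\geq\beta_d$, then for every schedule that is eventually equal to $\beta$, and every $t>0$,
\[
\liminf_{T\to\infty}\frac1T\int_0^TC(u+t,u)\,\d u\geq q_0(\beta).
\]
\item If $\beta>\beta_d$, then $\liminf_{T\to\infty}\int_0^1\big(\frac12\cR_\Lambda(u\beta)-e_T(uT)\big)_+\,\d u>0$.
\end{enumerate}
\end{theorem}

So the energy under slow cooling follows the liquid curve exactly up to $\beta_d$. The liquid need not be the equilibrium state of the deterministic model, as was observed for the sine transform in \cite{MPR}.

\begin{corollary}\label{cor:walsh}
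Let $J$ be the normalized Walsh--Hadamard matrix of order $n=4^k$. For $\beta$ in the nonempty interval $[6,\beta_d)$, slow cooling produces an ergodic state on the liquid curve, although $\liminf_n\frac1n\log\cZ_\beta>\phi(\beta)$.
\end{corollary}

By \cite{FMWW}, the free energy of this model equals $\phi(\beta)$ for $\beta<1/2$. It therefore has a static transition at some $\beta\leq6$, which the dynamics pass without noticing.

\begin{remark}
Equilibration in Theorem \ref{thm:transition}(a) is in relative entropy per spin, and we make no claim about total variation. The lag $t$ in the autocorrelation is fixed as $n\to\infty$. We do not treat external fields, and we do not decide whether a sudden quench equilibrates for all $\beta<\beta_d$.
\end{remark}

Section \ref{sec:prelim} collects preliminary estimates. Section \ref{sec:states} proves Theorem \ref{thm:states}, Sections \ref{sec:transition} and \ref{sec:hard} prove Theorem \ref{thm:transition}, and Section \ref{sec:det} proves Theorem \ref{thm:det}. The two corollaries are proved in Appendix \ref{app}.

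\section{Preliminaries}\label{sec:prelim}

We write $|u|$ for the Euclidean norm, and use the normalized quantities
\[
\langle u,u'\rangle=\frac{u\cdot u'}n,\qquad\|u\|^2=\langle u,u\rangle,\qquad\tr=\frac1n\operatorname{Tr},\qquad\|M\|_2^2=\tr MM^\top.
\]
The diagonal part of $M$ is $\Delta(M)$. Vectors are identified with diagonal matrices, and scalar functions act on vectors coordinatewise. Weak convergence of laws on $\R$ is measured by the bounded-Lipschitz metric $d_{\mathrm{BL}}$. When $\beta$ is fixed, we write $X=\beta J$, $\rho=\Law(\beta\Lambda)$, and $G,R,A$ for $G_\beta,R_\beta,A_\beta$. We also set $z_0=1+A$, so that $G(z_0)=1$.

\subsection{Uniform freeness and a first moment bound}

The law of $J$ is unchanged if $O$ is taken to be Haar distributed on $SO(n)$. A function $f(O)$ on this group that is $L$-Lipschitz in the unnormalized Frobenius norm satisfies \cite[Chapter 5]{Meckes}
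\begin{equation}\label{eq:conc}
\P(|f-\E f|>t)\leq2e^{-cnt^2/L^2}.
\end{equation}
The next lemma is a standard consequence; see \cite{JK} for related statements.

\begin{lemma}\label{lem:free}
Almost surely, for all $k\geq1$ and all continuous $f_1,\ldots,f_k$ with $\E f_i(\Lambda)=0$,
\[
\sup\big|\tr f_1(J)D_1\cdots f_k(J)D_k\big|\to0.
\]
The supremum is over diagonal matrices with $\|D_i\|_\op\leq1$ for all $i$ and $\tr D_i=0$ for $i<k$.
\end{lemma}

\begin{proof}
By approximation, it suffices to treat fixed polynomials $f_i$. For any deterministic sequence of admissible $D_i$, the expected trace tends to zero. Indeed, we may pass to a subsequence along which the $D_i$ have a joint limit law, center $D_k$, and use that $J$ is asymptotically free from deterministic matrices \cite{CS}. The trace is $Cn^{-1/2}$-Lipschitz in $O$, so a deviation of size $\delta$ has probability at most $2e^{-c\delta^2n^2}$. The admissible tuples have a $\delta$-net of size $(C/\delta)^{kn}$ in operator norm. A union bound and Borel--Cantelli complete the proof.
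\end{proof}

\begin{lemma}\label{lem:first}
Almost surely, for every compact $I\subset(0,\bar\beta)$ and $\delta>0$ there is $c>0$ such that, uniformly over $\beta\in I$ and all laws $\nu$,
\[
\frac1n\log\cZ_\beta\leq\phi(\beta)+o(1),\qquad c\,\nu\big(d_{\mathrm{BL}}(\pi_\sigma,\gamma_{A_\beta})\geq\delta\big)\leq K_\beta(\nu)+o(1).
\]
In particular, $K_\beta(\nu_n)\to0$ implies that $(\nu_n)$ has field law $\gamma_{A_\beta}$.
\end{lemma}

\begin{proof}
Fix $\beta$ and $\sigma$. Let $D=\beta\diag(\lambda_i)$, $x=O^\top\sigma/\sqrt n$, and $Q=x^\top(z_0-D)x$. Since $Q\geq1+\log Q$,
\[
e^{\beta H(\sigma)}=e^{n(z_0-Q)/2}\leq e^{n(z_0-1)/2}Q^{-n/2}.
\]
If $g\sim\cN(0,(z_0-D)^{-1})$, then $g/|g|$ has density $\det(z_0-D)^{1/2}Q^{-n/2}$ with respect to the uniform law on the sphere. Let $\tilde\P$ be the law of $O$ tilted by this density. Differentiating in $\beta$ shows that $\phi(\beta)=\log2+\frac12(z_0-1)-\frac12\E\log(z_0-\beta\Lambda)$. Hence for every event $F$,
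\begin{equation}\label{eq:spherical}
\E[e^{\beta H(\sigma)}1_F]\leq2^{-n}e^{n\phi(\beta)+o(n)}\,\tilde\P(F).
\end{equation}
Under $\tilde\P$ we have $Q\to1$, so equality holds when $F$ is the whole space. This recovers the rank-one spherical integral of \cite{GM}.

The quantities $\|g\|^2$, $\langle g,Dg\rangle$, and $\|Dg\|^2$ converge to $1$, $A$, and $A+A^2$, with exponentially small deviation probabilities. Given $x$, we have
\[
X\sigma=(x^\top Dx)\,\sigma+\big(|Dx|^2-(x^\top Dx)^2\big)^{1/2}\sqrt n\,\omega,
\]
where $\omega$ is uniform on the unit sphere of $\sigma^\perp$. So under $\tilde\P$, the vector $(\sigma_i(X\sigma)_i)_i$ can be coupled to i.i.d.\ $\gamma_A$ variables, within any fixed error in $\|\cdot\|$, outside an event of exponentially small probability. By Sanov's theorem, $\sigma$ belongs to $\mathcal B=\{d_{\mathrm{BL}}(\pi_\sigma,\gamma_A)\geq\delta\}$ with exponentially small $\tilde\P$-probability. Summing \eqref{eq:spherical} over $\sigma$ and applying Markov's inequality gives, almost surely,
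\[
\cZ_\beta\leq e^{n\phi(\beta)+o(n)},\qquad\cZ_{\mathcal B}:=\sum_{\sigma\in\mathcal B}e^{\beta H(\sigma)}\leq e^{n(\phi(\beta)-c)+o(n)}.
\]

Both $\beta H/n$ and $\pi_\sigma$ are Lipschitz in $\beta$, uniformly in $\sigma$. So the first bound extends from a dense set of $\beta$. The second bound for $(\delta/2,2c)$ implies the bound for $(\delta,c)$ on a deterministic neighborhood of $\beta$, and we cover $I$ by finitely many such neighborhoods. Finally, if $p=\nu(\mathcal B)$, then $S(\nu)+\beta\E_\nu H\leq\log2+p\log\cZ_{\mathcal B}+(1-p)\log\cZ_\beta$.
\end{proof}

\subsection{Discrete gradients and Glauber dynamics}

Let $\sigma^j$ be $\sigma$ with spin $j$ flipped, and let $\nabla_jf=\frac12\sigma_j(f(\sigma)-f(\sigma^j))$. This function does not depend on $\sigma_j$, and
\begin{equation}\label{eq:leibniz}
\nabla_j(fg)=f\nabla_jg+g\nabla_jf-2\sigma_j\nabla_jf\,\nabla_jg.
\end{equation}
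A \emph{field} is a map $F:\{\pm1\}^n\to\R^n$, and $\nabla F$ is the matrix with entries $(\nabla F)_{ij}=\nabla_jF_i$. A sequence of fields is \emph{regular} if $\|F\|+\|\nabla F\|_\op$ is bounded uniformly in $\sigma$ and $n$.

If $F^1,\ldots,F^r$ are regular and $\psi$ has bounded first and second derivatives, Taylor's formula gives
\begin{equation}\label{eq:chain}
\nabla\psi(F^1,\ldots,F^r)=\sum_l\partial_l\psi\,\nabla F^l+E,\qquad|E_{ij}|\leq C\sum_l(\nabla_jF^l_i)^2.
\end{equation}
The absolute row and column sums of $E$ are bounded, so $\psi(F^1,\ldots,F^r)$ is regular. For regular $U$ and $F$, \eqref{eq:leibniz} gives
\begin{equation}\label{eq:macro}
|\nabla\langle U,F\rangle|^2\leq C/n,
\end{equation}
where $C$ is polynomial in the regularity bounds.

The generator of Glauber dynamics is $Lf=\sum_j(\bar m_j-\sigma_j)\nabla_jf$, and spin $j$ flips at rate $c_j=\frac12(1-\sigma_j\bar m_j)$. Let $P_{s,t}$ be the transition operators for a schedule $b$, and write $P_t$ when the temperature is constant. The following is a gradient bound in the style of Bakry and \'Emery \cite{BE}.

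\begin{lemma}\label{lem:gradient}
There is $C$, depending only on upper bounds for $b$ and $\|J\|_\op$, such that
\[
|\nabla P_{s,t}f|^2\leq e^{C(t-s)}P_{s,t}|\nabla f|^2,\qquad P_{s,t}f^2-(P_{s,t}f)^2\leq e^{C(t-s+1)}P_{s,t}|\nabla f|^2.
\]
Hence $P_{s,t}$ maps regular fields to regular fields, increasing the bound by at most a factor $e^{C(t-s+1)}$.
\end{lemma}

\begin{proof}
Let $g=\nabla u$ for a function $u$. By \eqref{eq:leibniz},
\[
\nabla_jLu=Lg_j-g_j+\sum_k\nabla_j\bar m_k\,(g_k-2\sigma_j\nabla_kg_j).
\]
Also $L|g|^2-2g\cdot Lg=4\sum_{j,k}c_k(\nabla_kg_j)^2$. The field $\bar m$ is regular, and $|\nabla_j\bar m_k|\leq C|J_{jk}|(1-\bar m_k^2)\leq4C|J_{jk}|c_k$. By Cauchy--Schwarz, $L|g|^2-2g\cdot\nabla Lu\geq-C'|g|^2$. Thus $r\mapsto e^{C'r}P_{s,r}|\nabla P_{r,t}f|^2$ is nondecreasing, which gives the first bound. The second follows from the first and
\[
P_{s,t}f^2-(P_{s,t}f)^2=4\int_s^tP_{s,r}\sum_kc_k(\nabla_kP_{r,t}f)^2\,\d r.
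\]
For a field $F$, apply the first bound to $f=u\cdot F$ for each unit vector $u$.
\end{proof}

Let $\nu_t$ be the law of the dynamics at time $t$. At fixed $\beta$, the rate of decrease of $\DKL(\nu_t\|\mu_\beta)$ is at least the sum over $j$ of the expected relative entropies between the conditional laws of $\sigma_j$. By Pinsker's inequality, this sum is at least $\frac n2\eps_\beta(\nu_t)^2$. So for a differentiable schedule,
\begin{equation}\label{eq:balance}
\frac{\d}{\d t}\,\frac{S(\nu_t)+b(t)\E_{\nu_t}H}n\geq b'(t)\,\frac{\E_{\nu_t}H}n+\frac12\eps_{b(t)}(\nu_t)^2.
\end{equation}

\subsection{Scalar computations}

Call a law $\varpi$ on $\R$ \emph{symmetric} if $e^{-x}\varpi(\d x)$ is an even measure. Equivalently, $\int(1-\tanh)f\,\d\varpi=0$ for all smooth odd $f$ of compact support. Symmetry is preserved by weak limits and by convolution with $\gamma_s$.

\begin{lemma}\label{lem:Phi}
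Let $\varpi$ be symmetric and $a>0$. For $s\in[0,a]$, define
\[
v(s)=\int\sech^2\d(\varpi*\gamma_s),\qquad z(s)=a-s+\frac1{v(s)},\qquad\Phi(s)=a-z(s)+\frac1{G(z(s))},
\]
and suppose $z(0)>\beta\lambda_+$. Then $v'(s)=-\int\sech^4\d(\varpi*\gamma_s)$, the function $z$ is nondecreasing, $\Phi$ is smooth, and
\begin{equation}\label{eq:Phiprime}
\Phi'(s)=\int\Big(\frac1{(z(s)-x)G(z(s))}-1\Big)^2\rho(\d x)\cdot\int\Big(\frac{\sech^2}{v(s)}-1\Big)^2\d(\varpi*\gamma_s).
\end{equation}
In particular, $\Phi'(s)>0$ for $s>0$.
\end{lemma}

\begin{proof}
With $g=\sech^2$, we have $v'=\int(g'+\frac12g'')=\int g\,(3\tanh^2-2\tanh-1)$, integrating against $\varpi*\gamma_s$. Symmetry gives $\int g\tanh=\int g\tanh^2$, so $v'=-\int g^2$. Then $z'=\int g^2/v^2-1$ is the second factor in \eqref{eq:Phiprime}. The derivative of $1/G(z)-z$ is the first factor.
\end{proof}

Let $\Psi_\beta(s)=R_\beta(1)-R_\beta(\sv(s))$ be the right side of \eqref{eq:fp}.

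\begin{lemma}\label{lem:scalar}
\begin{enumerate}[(a)]
\item We have $\beta_d>0$, and $s_*(\beta)>0$ if and only if $\beta\geq\beta_d$. For all but countably many $\beta>\beta_d$, $\Psi_\beta'(s_*)\neq1$.
\item For $\pi=\gamma_A$, the recursion \eqref{eq:recursion} is well-defined, $\pi_k=\gamma_{A-a_k}$, and $A-a_k\downarrow s_*(\beta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $x=G_1(z)$ and $g_p=\E(z-\Lambda)^{-p}$. Then $\cR_\Lambda'(x)=x^{-2}-1/g_2\in(0,x^{-2})$ and $(x\cR_\Lambda)'(x)=z-g_1/g_2$. The derivative of the last expression in $z$ is $2-2g_1g_3/g_2^2<0$. Thus $x\cR_\Lambda(x)$ is strictly convex, and for $s>0$,
\[
\partial_\beta\Psi_\beta(s)=(x\cR_\Lambda)'(\beta)-(x\cR_\Lambda)'(\beta\sv(s))>0.
\]
Since $\Psi_\beta$ is bounded, a positive solution at one $\beta$ gives a positive solution at every larger $\beta$. For small $\beta$ there is none, because $\Psi_\beta(s)\leq C\beta^2(1-\sv(s))\leq C\beta^2s$. If $\beta_d<\bar\beta$, the solutions cannot tend to zero as $\beta\downarrow\beta_d$, since $\Psi_\beta'(0)=R_\beta'(1)<1$. So there is a positive solution at $\beta_d$.

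Because $\partial_\beta\Psi_\beta>0$, the positive solutions are covered by countably many graphs of real-analytic functions $s\mapsto\beta(s)$. If $\Psi_\beta'(s_*)=1$, then $\beta$ is a critical value of one of these functions, and there are only countably many such values.

(b) Apply Lemma \ref{lem:Phi} with $\varpi=\delta_0$ and $a=A$, so that $z(0)=z_0$. The numbers $s_k=A-a_k$ satisfy $s_1=A$ and $s_{k+1}=\Phi(s_k)$. The map $\Phi$ is increasing and $\Phi(0)=0$. Also $\Phi(A)<A$, since $z-1/G(z)>0$ by Jensen's inequality. So $s_k$ decreases to the largest fixed point of $\Phi$ in $[0,A]$. Finally, $\Phi(s)=s$ is equivalent to $G(z(s))=\sv(s)$, which is \eqref{eq:fp}, and every solution of \eqref{eq:fp} lies in $[0,A]$.
\end{proof}

\section{Locally stationary states}\label{sec:states}

In this section we prove Theorem \ref{thm:states}. Fix a realization of $J$ for which Lemma \ref{lem:free} holds, and a locally stationary sequence $\nu=\nu_n$ with field law $\pi$. No further randomness of $J$ is used. Write
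\[
y=X\sigma,\qquad w=\diag(1-\bar m_j^2),\qquad\langle U,F\rangle_\nu=\E_\nu\langle U,F\rangle,\qquad\|F\|_\nu^2=\langle F,F\rangle_\nu.
\]
For matrices or vectors depending on $\sigma$, we write $M\approx M'$ if $\E_\nu\|M-M'\|_2^2\to0$.

\subsection{Words}

A \emph{word of length $k\geq1$} is a product $f_1(X)D_1\cdots f_k(X)D_k$. Here the $f_i$ are fixed continuous functions with $\int f_i\,\d\rho=0$. The $D_i=D_i(\sigma)$ are uniformly bounded diagonal matrices, with $\tr D_i\to0$ in probability for $i<k$. The last factor $D_k$ is arbitrary. By Lemma \ref{lem:free}, the normalized trace of a word tends to zero in probability.

\begin{lemma}\label{lem:words}
Let $\Omega=f_1(X)D_1\cdots f_k(X)D_k$ and $\Omega'=f_1'(X)D_1'\cdots f_l'(X)D_l'$ be words. Then
\begin{enumerate}[(a)]
\item $\Delta(\Omega)\approx0$ and $\E_\nu\frac1n\sum_{i,j}\Omega_{ij}^4\to0$.
\item $\Delta(\Omega\Omega'^\top)\approx0$ if $k\neq l$, and $\Delta(\Omega\Omega'^\top)\approx\prod_{i=1}^k\big(\int f_if_i'\,\d\rho\cdot\tr D_iD_i'\big)I$ if $k=l$.
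\end{enumerate}
\end{lemma}

\begin{proof}
We have $\|\Delta(\Omega)\|_2^2=\tr\Omega\Delta(\Omega)$, which is the trace of a word. For the fourth powers, we may assume $D_k=I$. If $S,S'$ are independent diagonal matrices of uniform signs, then
\[
\frac1n\sum_{i,j}\Omega_{ij}^4=\E_{S,S'}\tr\big(\Omega S\Omega^\top S'\Omega S\Omega^\top S'\big).
\]
This is again the trace of a word, since $\tr S,\tr S'\to0$ in probability.

For (b), split the middle factor $D_kD_l'$ of $\Omega\Omega'^\top$ into its trace and a centered part. In the trace term, split $f_kf_l'$ in the same way. Both centered terms are words, so their diagonals are negligible by (a). What remains is $\int f_kf_l'\,\d\rho\cdot\tr D_kD_l'$ times a product of the same form with both lengths reduced by one. Repeating this, we reach the identity matrix if $k=l$, and a word or its transpose otherwise.
\end{proof}

In particular $\Delta(X)\approx0$, so $\bar m\approx\tanh y$. If $h$ is regular and $\nabla h\approx\Theta$ for a word $\Theta$, then \eqref{eq:chain} and Lemma \ref{lem:words}(a) give, for $\psi=\psi(y,h)$ with bounded first and second derivatives,
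\begin{equation}\label{eq:chain2}
\nabla\psi\approx\partial_y\psi\,X+\partial_h\psi\,\Theta,\qquad\E_\nu\frac1n\sum_{i,j}(\nabla_j\psi_i)^4\to0.
\end{equation}

\subsection{Integration by parts}

Let $U$ be a field, and let $M=M(\sigma)$ be a matrix with uniformly bounded operator norm. We write $U\simeq\delta(M)$, and think of $U$ as the divergence of $M$, if
\[
\langle U,F\rangle_\nu-\E_\nu\tr(\nabla F\,wM^\top)\to0
\]
uniformly over fields $F$ with $\|F\|_\nu^2+\E_\nu\|\nabla F\|_2^2\leq1$. This relation is linear, and is unaffected by negligible changes in $U$ or $M$. Define the Dirichlet form $\cE(U,F)=\E_\nu\tr(\nabla U\,w\,\nabla F^\top)$, and write $\cE(F)=\cE(F,F)$.

\begin{lemma}\label{lem:rules}
\begin{enumerate}[(a)]
\item $\sigma-\tanh y\simeq\delta(I)$.
\item For regular $U$ and $F$, $|\langle U,LF\rangle_\nu+\cE(U,F)|\leq C\eps_\beta(\nu)$, where $C$ depends only on their regularity bounds.
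\item If $U\simeq\delta(M)$, then $f(X)U\simeq\delta(f(X)M)$ for continuous $f$.
\item If $U\simeq\delta(M)$ and $\psi$ is bounded and as in \eqref{eq:chain2}, then $\psi U-\Delta(\nabla\psi\,wM^\top)\simeq\delta(\psi M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For any field $F$,
\[
(\sigma_j-\bar m_j)F_j-(1-\bar m_j^2)\nabla_jF_j=(\sigma_j-\bar m_j)\big[F_j-(\sigma_j+\bar m_j)\nabla_jF_j\big].
\]
The bracket does not depend on $\sigma_j$. Conditioning on the other spins and applying Cauchy--Schwarz,
\[
\big|\langle\sigma-\bar m,F\rangle_\nu-\E_\nu\tr(\nabla F\,w)\big|\leq\eps_\beta(\nu)\big(\|F\|_\nu+2\|\Delta(\nabla F)\|_\nu\big).
\]
This proves (a). For (b), apply this bound to the field $\nabla F^\top U$. Its $j$th coordinate is $\nabla_jF\cdot U$, whose $j$th derivative is $\nabla_jF\cdot\nabla_jU$. For (c), use $f(X)F$ as the test field.

For (d), use $\psi F$ as the test field. This is allowed because $\psi$ is bounded and the rows of $\nabla\psi$ have bounded length. Expand $\nabla(\psi F)$ by \eqref{eq:leibniz}. The first two terms give the claim. The third contributes at most
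\[
2\,\E_\nu\Big[\|\nabla F\|_2\Big(\frac1n\sum_{i,j}(\nabla_j\psi_i)^4\Big)^{1/4}\Big(\frac1n\sum_{i,j}M_{ij}^4\Big)^{1/4}\Big],
\]
which tends to zero by \eqref{eq:chain2}.
\end{proof}

\subsection{Cavity fields}

\begin{definition}\label{def:cavity}
A regular field $h$ is a \emph{cavity field of depth $k$} with constant $a$ if $\nabla h\approx\Theta$ for a word $\Theta$ of length $k$, and
\begin{equation}\label{eq:cavity}
\zeta:=y-h-a\sigma\simeq\delta(N),\qquad\Delta(XwN^\top)\approx aI,
\end{equation}
where $N$ is a finite sum of words of length less than $k$. We require $a>0$ if $k\geq2$.
\end{definition}

The field $h=y$ is a cavity field of depth one, with $a=0$ and $N=0$. For a cavity field $h$, put $m=\tanh h$ and
\[
\psi(y,h)=\frac1{2\cosh y\cosh h}\int_{-1}^1e^{a(1-t^2)/2+(y-h)t}\,\d t.
\]
This function is even in $(y,h)$. It and all its derivatives are bounded, because $e^{|y-h|}\leq4\cosh y\cosh h$. Integrating the $t$-derivative of the integrand gives $(y-h-a\tanh y)\psi-a\partial_y\psi=\tanh y-\tanh h$. Equivalently,
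\begin{equation}\label{eq:stein}
\sigma-m=(1+a\psi)(\sigma-\tanh y)+\psi\zeta-a\,\partial_y\psi.
\end{equation}
Say that a regular field $F$ has \emph{depth at least $k$} if $\nabla F$ is, up to $\approx$, a finite sum of terms $D\Omega$, with $D$ bounded and diagonal and $\Omega$ a word of length at least $k$.

\begin{lemma}\label{lem:cavity}
Let $h$ be a cavity field of depth $k$ with constant $a$.
\begin{enumerate}[(a)]
\item There is a probability law $\pi_h$ with $\pi=\pi_h*\gamma_a$. The empirical law of $(\sigma_ih_i,\sigma_i\zeta_i)$ converges in probability to $\pi_h\otimes\cN(0,a)$.
\item $\sigma-m\simeq\delta(M)$, where $M=(1+a\psi)+\psi N$.
\item If $F$ has depth at least $k$, then $\langle\zeta,F\rangle_\nu\to0$ and $\langle\sigma-m,F\rangle_\nu\to0$. Also $\langle\zeta,\sigma\rangle_\nu\to0$ and $\langle\zeta,y\rangle_\nu\to a$.
\item The law $\pi_h$ is symmetric. With $v=\int\sech^2\d\pi_h$, both $\langle\sigma,m\rangle_\nu$ and $\|m\|_\nu^2$ tend to $1-v$. In probability, $\tr((1+a\psi)w)\to v$, and $\tr\psi\to v$ if $k\geq2$.
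\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $\theta,\theta'\in\R$, define the complex field $F_j=\sigma_j\exp(\mathrm i\theta\sigma_j\zeta_j+\mathrm i\theta'\sigma_jh_j)$, and let $\chi(\theta,\theta')=\langle\sigma,F\rangle$. The field $F$ is regular. Treating the two values of $\sigma_j$ separately in \eqref{eq:chain2}, we have $\nabla F\approx\partial_yF\,X+\partial_hF\,\Theta+D$ for a bounded diagonal matrix $D$. By \eqref{eq:cavity} and Lemma \ref{lem:words},
\[
\tr(\nabla F\,wN^\top)-\mathrm ia\theta\chi\to0\quad\text{in }L^2(\nu).
\]
Let $Y=\langle\zeta,F\rangle-\mathrm ia\theta\chi=-\mathrm i(\partial_\theta\chi+a\theta\chi)$. This is bounded, and $|\nabla Y|^2\leq C/n$ by \eqref{eq:macro}. So $\nabla(\bar YF)\approx\bar Y\nabla F$. Testing $\zeta\simeq\delta(N)$ against $\bar YF$ gives $\E_\nu|Y|^2\to0$. Integrating in $\theta$,
\[
\chi(\theta,\theta')-e^{-a\theta^2/2}\chi(0,\theta')\to0\quad\text{in probability.}
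\]
Since $\sigma_jy_j=\sigma_j\zeta_j+\sigma_jh_j+a$, the quantity $e^{\mathrm ia\theta}\chi(\theta,\theta)$ converges to the characteristic function of $\pi$. This identifies the limit of $\chi(0,\theta)$, and hence that of $\chi(\theta,\theta')$. The empirical laws have bounded second moments, so they are tight, and (a) follows.

(b) By \eqref{eq:chain2}, \eqref{eq:cavity}, and Lemma \ref{lem:words}, we have $\Delta(\nabla\psi\,w)\approx0$ and $\Delta(\nabla\psi\,wN^\top)\approx a\partial_y\psi$. Lemma \ref{lem:rules}(a,d) then gives
\[
(1+a\psi)(\sigma-\tanh y)\simeq\delta(1+a\psi),\qquad\psi\zeta-a\partial_y\psi\simeq\delta(\psi N).
\]
Add these relations and use \eqref{eq:stein}.

(c) If $\Omega$ is a word of length at least $k$, then $\Delta(\Omega w)\approx0$ and $\Delta(\Omega wN^\top)\approx0$. With (b) and \eqref{eq:cavity}, this proves the first two limits. The other two follow by testing \eqref{eq:cavity} against $\sigma$ and $y$.

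(d) Taking $F=f(h)$ in (c), with $f$ odd, shows that $\pi_h$ is symmetric. Taking $F=m$ shows that $\langle\sigma,m\rangle_\nu$ has the same limit as $\|m\|_\nu^2$, which is $1-v$ by (a). Since $\psi$ is even and $w\approx\sech^2y$, part (a) also shows that both traces converge in probability to constants. To find them, test (b) against $\sigma$ and $y$:
\[
\langle\sigma-m,\sigma\rangle_\nu=\E_\nu\tr((1+a\psi)w)+o(1),\qquad\langle\sigma-m,y\rangle_\nu=a\,\E_\nu\tr\psi+o(1).
\]
The first left side tends to $v$. In the second, write $y=h+\zeta+a\sigma$. By (c), both $h$ and $\zeta$ are asymptotically orthogonal to $\sigma-m$, so the left side tends to $av$.
\end{proof}

The next lemma is the inductive step. Its first assertion ensures that the iteration never reaches the spectrum.

\begin{lemma}\label{lem:step}
In the setting of Lemma \ref{lem:cavity}, let $z=a+1/v$. Then $z\geq z_0$. Moreover, with
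\[
W=\frac{(z-X)^{-1}}{G(z)}-I,\qquad h'=W\Big(\frac mv-h\Big),\qquad a'=z-\frac1{G(z)},
\]
the field $h'$ is a cavity field of depth $k+1$ with constant $a'\in(0,A]$. Its word is $WD\Theta$, where $D=v^{-1}\sech^2h-1$.
\end{lemma}

\begin{proof}
Let $u=m/v-h$. Then $\nabla u\approx D\Theta$ and $\tr D\to0$. Define
\[
V=\frac{\sigma-m}v-\zeta=(z-X)\sigma-u.
\]
By Lemma \ref{lem:cavity}(b), $V\simeq\delta(D_0+D_1N)$, where $D_0=(1+a\psi)/v$ and $D_1=\psi/v-1$. By Lemma \ref{lem:cavity}(d), $\tr(D_0w)\to1$. Also $\tr D_1\to0$, unless $k=1$, in which case $N=0$.

Let $f$ be continuous. Splitting $f$ into its mean and a centered part, Lemma \ref{lem:words} shows that $\Delta(f(X))\approx(\int f\,\d\rho)I$, and that $\Delta(f(X)wN^\top)$ is asymptotically a scalar matrix. Therefore
\[
\langle V,f(X)\sigma\rangle_\nu\to\int f\,\d\rho.
\]
The same splitting shows that $f(X)u$ has depth at least $k$, so $\langle V,f(X)u\rangle_\nu\to0$. Consequently
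\[
\langle V,f(X)V\rangle_\nu\to\int f(x)(z-x)\,\rho(\d x).
\]
The limit is nonnegative for all $f\geq0$, so $z\geq\beta\lambda_+$. Now take $f(x)=(z+\kappa-x)^{-1}$ with $\kappa>0$. Since $\|\sigma\|=1$, Cauchy--Schwarz gives
\[
G(z+\kappa)^2\leq\lim_n\|f(X)V\|_\nu^2=\int\frac{z-x}{(z+\kappa-x)^2}\,\rho(\d x)\leq G(z+\kappa).
\]
So $G(z+\kappa)\leq1$ for all $\kappa>0$, and $z\geq z_0$. The function $z-1/G(z)$ is positive and decreasing, and equals $A$ at $z_0$. Hence $a'\in(0,A]$.

The matrix $W$ is a centered function of $X$, so $h'$ is regular and $\nabla h'\approx WD\Theta$ is a word of length $k+1$. Since $W(z-X)=X-a'$, Lemma \ref{lem:rules}(c) gives
\[
y-h'-a'\sigma=WV\simeq\delta(N'),\qquad N'=WD_0+WD_1N.
\]
This is a sum of words of length at most $k$, and $WD_0$ is the only one of length one. Finally $\tr XW\to(zG(z)-1)/G(z)=a'$, so Lemma \ref{lem:words}(b) gives $\Delta(XwN'^\top)\approx a'I$.
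\end{proof}

\subsection{Proof of Theorem \ref{thm:states}}

Starting from $h^1=y$, Lemma \ref{lem:step} constructs cavity fields $h^k$ of every depth. Their parameters follow \eqref{eq:recursion}, which is therefore well-defined. Write $m^k=\tanh h^k$, $\zeta^k=y-h^k-a_k\sigma$, and $q_k=1-v_k$.

\medskip\noindent\textbf{Step 1 (convergence to a TAP solution).}
By Lemma \ref{lem:cavity}(c), $\langle\zeta^k,\zeta^l\rangle_\nu\to a_k$ for $l\geq k$. Hence
\begin{equation}\label{eq:increments}
\|\zeta^{k+1}-\zeta^k\|_\nu^2\to a_{k+1}-a_k,
\end{equation}
so $a_k$ increases to a limit $a\in(0,A]$. By L\'evy's continuity theorem, $\pi_k$ converges to a symmetric law $\varpi$, and $\pi_k=\varpi*\gamma_{s_k}$ with $s_k=a-a_k$. Thus $v_k\to1-q>0$. Passing to the limit in \eqref{eq:recursion} gives $G(a+1/(1-q))=1-q$, that is, $a=R(1-q)$.

Multiplying the definition of $h^{k+1}$ by $z_k-X$ and rearranging,
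\[
h^k-(X-a_{k+1})m^k=v_k(a_{k+1}-a_k)h^k-v_k(z_k-X)(h^{k+1}-h^k).
\]
Here $\limsup_n\|h^k\|_\nu$ and $v_kz_k$ are bounded uniformly in $k$. By \eqref{eq:increments},
\begin{equation}\label{eq:tap}
\lim_{k\to\infty}\limsup_{n\to\infty}\|h^k-(X-a)m^k\|_\nu=0.
\end{equation}

\medskip\noindent\textbf{Step 2 (parts (b) and (c)).}
Part (b) is Lemma \ref{lem:scalar}(b). Since $x\tanh x\geq\tanh^2x$, we have $\|m^k\|_\nu^2\leq\langle h^k,m^k\rangle_\nu$. With \eqref{eq:tap}, this gives $q\leq(\beta\lambda_+-a)q$. So $q>0$ implies $a\leq\beta\lambda_+-1$. If $q=0$, then $\varpi=\delta_0$ and $a=A$, so $\pi=\gamma_A$. By (b), $q_*(\beta)=0$, and hence $\beta<\beta_d$.

\medskip\noindent\textbf{Step 3 (deep cavity fields are slow).}
Define $\Phi$ from $(\varpi,a)$ as in Lemma \ref{lem:Phi}, so that $s_{k+1}=\Phi(s_k)$. Lemma \ref{lem:words}(b) and \eqref{eq:Phiprime} give
\[
\limsup_n\cE(m^k)\leq\lim_n\E_\nu\|\nabla h^k\|_2^2=\beta^2\Var\Lambda\prod_{j<k}\Phi'(s_j).
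\]
If $\Phi'(0)=0$, this product tends to zero, because $s_j\to0$. Otherwise $\log\Phi'$ is Lipschitz on $[0,a]$, and $s_j$ is strictly decreasing. By the mean value theorem,
\[
\Phi'(s_j)\leq e^{C(s_j-s_{j+1})}\,\frac{s_{j+1}-s_{j+2}}{s_j-s_{j+1}}.
\]
So the product is at most $e^{Ca}(s_k-s_{k+1})/(s_1-s_2)$. In both cases,
\begin{equation}\label{eq:slow}
\lim_{k\to\infty}\limsup_{n\to\infty}\cE(m^k)=0.
\end{equation}

\medskip\noindent\textbf{Step 4 (part (a)).}
Let $F_t=P_t\,\id$, where $\id(\sigma)=\sigma$, so that $C_\nu(t)=\langle\sigma,F_t\rangle_\nu$. By Lemma \ref{lem:gradient}, these fields are regular, uniformly for $t$ in compact sets. Lemma \ref{lem:rules}(b) shows that $\frac{\d}{\d s}\langle F_s,F_{2t-s}\rangle_\nu\to0$ and $\frac{\d}{\d t}\|F_t\|_\nu^2+2\cE(F_t)\to0$, locally uniformly. Hence
\begin{equation}\label{eq:reversible}
C_\nu(2t)=\|F_t\|_\nu^2+o(1)=1-2\int_0^t\cE(F_s)\,\d s+o(1).
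\end{equation}
The functions $C_\nu$ are locally equi-Lipschitz. Let $c(t)$ be any subsequential limit. By \eqref{eq:reversible}, it is nonnegative and nonincreasing.

For the upper bound, \eqref{eq:reversible} provides times $r_n\in[t,2t]$ with $\cE(F_{r_n})\leq1/t$. We may assume $r_n\to r$. Test Lemma \ref{lem:cavity}(b) against $F_{r_n}$. This gives
\[
c(r)\leq\sqrt{q_k\,c(2r)}+C_kt^{-1/2}\leq\tfrac12\big(q_k+c(r)\big)+C_kt^{-1/2},
\]
where $C_k$ bounds $\|M\|_\op$ at depth $k$ and depends only on $(\rho,\pi,k)$. So $c(2t)\leq q_k+2C_kt^{-1/2}$, and we optimize over $k$.

For the lower bound, Lemma \ref{lem:rules}(b) and \eqref{eq:reversible} give
\[
\langle F_t,m^k\rangle_\nu=\langle\sigma,m^k\rangle_\nu-\int_0^t\cE(F_s,m^k)\,\d s+o(1)\geq q_k-\sqrt{t\,\cE(m^k)}+o(1).
\]
The left side is at most $\sqrt{q_k\,c(2t)}+o(1)$. Letting $n\to\infty$ and then $k\to\infty$, and using \eqref{eq:slow}, we obtain $c(2t)\geq q$. \qed

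\section{The glass transition}\label{sec:transition}

We now prove parts (a)--(c) of Theorem \ref{thm:transition}. The laws $\pi_\sigma$ have uniformly bounded second moments. They therefore lie in a $d_{\mathrm{BL}}$-compact set, on which the mean is continuous. The mean of $\pi_\sigma$ is $2\beta H(\sigma)/n$. Flipping one spin moves $\pi_\sigma$ by $O(n^{-1/2})$.

\begin{lemma}\label{lem:localize}
Let $Y_n$ map $\{\pm1\}^n$ to a fixed compact metric space, and suppose that a spin flip moves $Y_n$ by $o(1)$, uniformly. Suppose $(\nu_n)$ is locally stationary and the law of $Y_n$ under $\nu_n$ converges to $\Pi$. Then for every $x$ in the support of $\Pi$, there is a locally stationary sequence along which $Y_n\to x$ in probability.
\end{lemma}

\begin{proof}
Condition $\nu_n$ on the event that $Y_n$ lies in a ball around $x$ whose boundary is $\Pi$-null. This event has probability bounded away from zero. The conditional spin means are unchanged, except at configurations with a neighbor outside the event, and these have probability $o(1)$. So the conditioned sequence is locally stationary. Let the radius tend to zero slowly.
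\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transition}(c)]
Let $\bar\nu_n$ be the average of $\Law(\sigma_u)$ over $u\in[0,T_n]$. The functional $\eps_\beta(\nu)^2$ is convex in $\nu$, being a sum of terms $\ell_1(\nu)^2/\ell_2(\nu)$ with $\ell_1,\ell_2$ linear. By \eqref{eq:balance}, $\eps_\beta(\bar\nu_n)^2\leq C/T_n$.

The average in the theorem equals $\E_{\bar\nu_n}g$, where $g=\langle\sigma,P_t\,\id\rangle$. By \eqref{eq:macro}, Lemma \ref{lem:localize} applies to $Y_n=(\pi_\sigma,g)$. Let $(\pi,x)$ lie in the support of a subsequential limit law. Then some locally stationary sequence has field law $\pi$, and its autocorrelation at time $t$ converges to $x$. By Theorem \ref{thm:states}(a,c), $x\geq q_0(\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transition}(b)]
By \eqref{eq:balance} and Lemma \ref{lem:first},
\[
\int_0^\infty\eps_\beta(\nu_nP_u)^2\,\d u\leq2K_\beta(\nu_n)+o(1)\to0.
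\]
So there are times $u_n\to0$ for which $\nu_n'=\nu_nP_{u_n}$ is locally stationary. Also $K_\beta(\nu_n')\to0$, so $\nu_n'$ has field law $\gamma_A$. Theorem \ref{thm:states}(a,b) applies to $\nu_n'$. With $g$ as above, $|Lg|\leq2\sqrt n\,|\nabla g|$ is bounded, so $C_{\nu_n'}(t)-C_{\nu_n}(t)=O(u_n)$.
\end{proof}

Part (a) rests on the following stability estimate.

\begin{lemma}\label{lem:energy}
For each $\beta_1<\beta_d$ there is $C$ such that, for all $\beta\in(0,\beta_1]$ and all locally stationary sequences at $\beta$,
\[
\limsup_n\Big|\frac1n\E_{\nu_n}H-\phi'(\beta)\Big|\leq C\limsup_nK_\beta(\nu_n).
\]
\end{lemma}

\begin{proof}
Call $\pi$ \emph{admissible} at $\beta$ if it is the field law of a locally stationary sequence at $\beta$. By Lemma \ref{lem:localize}, every limit law $\Pi$ of $\pi_\sigma$ under $\nu_n$ is supported on admissible laws. Note that $\gamma_{A_\beta}$ has mean $2\beta\phi'(\beta)$.

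If $\beta\lambda_+<1$, then $q>0$ is impossible in Theorem \ref{thm:states}(c). So only $\gamma_{A_\beta}$ is admissible, and the left side is zero.

It remains to treat $\beta\in I=[1/\lambda_+,\beta_1]$. We claim that for some $\delta>0$ and all $\beta\in I$, the only admissible law within distance $\delta$ of $\gamma_{A_\beta}$ is $\gamma_{A_\beta}$ itself. Otherwise there are $\beta_j\to\beta\in I$ and laws $\pi^{(j)}\neq\gamma_{A_{\beta_j}}$, admissible at $\beta_j$, with $\pi^{(j)}\to\gamma_{A_\beta}$. By Lemma \ref{lem:scalar}, the recursion for $\gamma_{A_\beta}$ has $a_k\to A_\beta$. Fix $k$ with $a_k>\beta\lambda_+-1$. Deconvolution divides characteristic functions, so induction and L\'evy's theorem show that the first $k$ steps of \eqref{eq:recursion} for $(\beta_j,\pi^{(j)})$ converge to those for $(\beta,\gamma_{A_\beta})$. Thus $a_k^{(j)}>\beta_j\lambda_+-1$ for large $j$. Since $a_k^{(j)}$ increases with $k$, Theorem \ref{thm:states}(c) forces $q=0$ and $\pi^{(j)}=\gamma_{A_{\beta_j}}$. This is a contradiction.

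The claim and Lemma \ref{lem:first} give $\Pi(\pi\neq\gamma_{A_\beta})\leq c^{-1}\limsup_nK_\beta(\nu_n)$, with $c$ uniform over $I$. Since $H/n$ is bounded, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transition}(a)]
For $x\in[0,\beta]$, let $\nu_n^x$ be the law at the time when the inverse temperature equals $x$. Define
\[
\kappa_n(x)=\int_0^x\Big|\phi'(x')-\frac1n\E_{\nu_n^{x'}}H\Big|\,\d x'.
\]
Since $K_0(\nu_n^0)=0$, integrating \eqref{eq:balance} gives
\[
K_x(\nu_n^x)+\frac{T_n}{2\beta}\int_0^x\eps_{x'}(\nu_n^{x'})^2\,\d x'\leq\kappa_n(x).
\]
The functions $\kappa_n$ are equi-Lipschitz, and $K_\beta\geq-o(1)$. So every subsequence has a further subsequence along which $\kappa_n\to\kappa$ uniformly and $\eps_x(\nu_n^x)\to0$ for almost every $x$. For $\beta_1<\beta$, Lemma \ref{lem:energy} and Fatou's lemma give $\kappa(x)\leq C\int_0^x\kappa$ on $[0,\beta_1]$. By Gr\"onwall's inequality and continuity, $\kappa=0$ on $[0,\beta]$.

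Hence $K_\beta(\nu_n)\to0$. Both terms on the right of \eqref{eq:K} are at least $-o(1)$, so both tend to zero.
\end{proof}

\section{Failure of annealing beyond the threshold}\label{sec:hard}

We prove Theorem \ref{thm:transition}(d) for every $\beta>\beta_d$ with $\Psi_\beta'(s_*)\neq1$. This suffices by Lemma \ref{lem:scalar}(a). If annealing succeeded, we could branch the run at a well-chosen time to obtain many nearby TAP solutions whose differences are orthogonal. We show that such solutions do not exist. The use of many orthogonal vectors to strengthen concentration follows Subag \cite{Subag}. A related obstruction to finding stable local optima appears in \cite{HS}.

\begin{lemma}\label{lem:edge}
Fix $z>\beta\lambda_+$, a finite set $\cS\subset(0,\infty)$, and $c>0$. There are $\delta>0$ and $r\geq1$ such that the following holds almost surely for all large $n$. Let $B,B_1,\ldots,B_r$ be diagonal matrices with entries in $\cS$, such that $\tr B^{-1}\leq G(z)$ and each $B_l$ differs from $B$ in at most $\delta n$ entries. Then for all orthonormal $e_1,\ldots,e_r\in\R^n$,
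\[
\frac1r\sum_{l=1}^re_l^\top(z-X+B_l)e_l\geq\frac1{G(z)}-c.
\]
\end{lemma}

\begin{proof}
We first show that, for deterministic diagonal matrices $B$ with entries in $\cS$ and $\tr B^{-1}\leq v$, where $v\geq G(z)$,
\begin{equation}\label{eq:edge}
\liminf_n\E\,\lambda_{\min}(z-X+B)\geq1/v.
\end{equation}
Fix $\kappa>0$. Pass to a subsequence along which the frequencies of the entries of $B$ converge. By lowering at most $\kappa n$ entries to $\min\cS$, we may assume that every value that occurs has positive limiting frequency. As in \cite{CM}, couple $z-X$ to a GOE matrix $Y$ with the same ordered eigenvectors. Smoothing the quantile transform from below gives a continuous $f>0$ such that $f(Y)\preceq z-X$ for large $n$, and $\lim_n\tr f(Y)^{-1}\leq v+\kappa$.

A GOE matrix is strongly asymptotically free from deterministic matrices whose spectral laws converge without outliers \cite{FSW}. That is, the norms of all polynomials in the matrices converge almost surely to the norms of the same polynomials in free variables. So $\lambda_{\min}(f(Y)+B)$ converges to the bottom of the spectrum of $\mathfrak a_1+\mathfrak a_2$. Here $\mathfrak a_1,\mathfrak a_2$ are free positive variables with $\tau(\mathfrak a_i^{-1})\leq v+C\kappa$, and $\tau$ is the trace.

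We bound this spectrum as in Lehner \cite{Lehner}. The free product Hilbert space factors as $L^2(\mathfrak a_i)\otimes\mathcal F_i$, where $\mathcal F_i$ is spanned by the vacuum and the reduced words not starting with a letter of type $i$. Let $Q_i$ be the projection onto $\mathcal F_i$. On $L^2(\mathfrak a_i)$, Cauchy--Schwarz gives $\tau(g)^2\leq\tau(\mathfrak a_i^{-1})\tau(\mathfrak a_ig^2)$. Thus $\mathfrak a_i\succeq Q_i/\tau(\mathfrak a_i^{-1})$. Since $Q_1+Q_2\succeq I$, we get $\mathfrak a_1+\mathfrak a_2\succeq(v+C\kappa)^{-1}$. Letting $\kappa\to0$ proves \eqref{eq:edge}.

Now fix $B_1,\ldots,B_r$, and let $\mathcal M(O)$ be the minimum over orthonormal $e_l$ of the average in the lemma. For small $\delta$ and large $n$, \eqref{eq:edge} gives $\E\mathcal M\geq1/G(z)-c/2$, uniformly over the allowed matrices. The function $\mathcal M$ is $2\|X\|_\op/\sqrt r$-Lipschitz in $O$. By \eqref{eq:conc}, the inequality fails with probability at most $2e^{-c_1rn}$, where $c_1>0$ does not depend on $r$ or $\delta$. For small $\delta$, there are at most $|\cS|^ne^{c_1rn/3}$ choices of $(B,B_1,\ldots,B_r)$. Take $r$ with $\log|\cS|\leq c_1r/3$, and apply a union bound.
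\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:transition}(d)]
\textbf{Step 1 (constants).}
Let $v=\sv(s_*)$ and $a=R(v)$. For $v'$ near $v$, define $\vartheta(v')$ by $\int(\vartheta(v')+\cosh^2)^{-1}\d\gamma_{s_*}=v'$. Then $\vartheta(v)=0$ and $\vartheta'(v)=-1/\int\sech^4\d\gamma_{s_*}$. Since $\Psi_\beta'(s_*)=R'(v)\int\sech^4\d\gamma_{s_*}\neq1$, the function $R+\vartheta$ has nonzero derivative at $v$. So we can choose $v'\in(0,1)$, a number $\vartheta_0>-1$, and $c>0$ with
\[
R(v')+\vartheta_0\leq a-2c,\qquad\int(\vartheta_0+\cosh^2)^{-1}\d\gamma_{s_*}<v'.
\]
For $\kappa>0$, define the step function $\ell(x)=1/(1-t^2)$ on $(-1,1)$, where $t=\kappa(\lfloor|x|/\kappa\rfloor-1)_+$. Then $\operatorname{artanh}'\geq\ell(x)$ within distance $\kappa$ of $x$. Fix $\kappa$ so small that
\begin{equation}\label{eq:step}
\int(\vartheta_0+\ell\circ\tanh)^{-1}\d\gamma_{s_*}<v'.
\end{equation}
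Take $\delta$ and $r$ from Lemma \ref{lem:edge}, applied with $z=1/v'+R(v')$ and $\cS=\vartheta_0+\operatorname{range}(\ell)$. Note that $G(z)=v'$. Fix $0<\eta<\min(q_*,\delta\kappa^2/5)$.

\medskip\noindent\textbf{Step 2 (branching).}
Suppose $K_\beta(\nu_n)\to0$ along a subsequence. As in the proof of part (b), after extending the schedule by a time $o(1)$ at $\beta$, we may assume that $\nu_n$ is locally stationary with field law $\gamma_A$. Let $T=T_n$ be the final time. Let $h=h^k$ and $m=m^k$ be the cavity fields, where $k$ is large and fixed. They are odd functions of $\sigma$. The empirical law of $\sigma_ih_i$ converges to $\gamma_{A-a_k}$, and $A-a_k\downarrow s_*$.

Extend the process to negative times by stationary dynamics at inverse temperature zero. For $s\leq T$, let
\[
\Gamma(s)=\E\|m(\sigma_T)\|^2-\E\|P_{s,T}m(\sigma_s)\|^2.
\]
This is continuous in $s$, and $\Gamma(T)=0$. By sign symmetry, $\lim_{s\to-\infty}\Gamma(s)=\E\|m(\sigma_T)\|^2$, which tends to $q_k\geq q_*$ as $n\to\infty$. Choose $s=s_n$ with $\Gamma(s)=\eta$. Given $\sigma_s$, let $\sigma^{(0)},\ldots,\sigma^{(2r)}$ be independent copies of $\sigma_T$. Write $h^{(l)},m^{(l)}$ for the corresponding fields.

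Both the law of $\sigma_s$ and the conditional law of $\sigma_T$ satisfy $\Var f\leq n^{o(1)}\E|\nabla f|^2$, and $P_{s,T}m$ is regular with bound $n^{o(1)}$. This follows from Lemma \ref{lem:gradient} and $T=o(\log n)$. Negative times cost nothing, since the dynamics there contracts gradients and its transition laws are product measures. By \eqref{eq:macro}, for $l\neq l'$ the product $\langle m^{(l)},m^{(l')}\rangle$ concentrates around $\|P_{s,T}m(\sigma_s)\|^2$, which in turn concentrates around its mean. So in probability,
\[
\|m^{(l)}\|^2\to q_k,\qquad\langle m^{(l)},m^{(l')}\rangle\to q_k-\eta.
\]
In particular, the Gram matrix of the vectors $d_l=m^{(2l-1)}-m^{(2l)}$, $1\leq l\leq r$, converges to $2\eta I$.

\medskip\noindent\textbf{Step 3 (contradiction).}
Let $B=\vartheta_0+\ell(m^{(0)})$. Obtain $B_l$ from $B$ by lowering to $\vartheta_0+1$ each entry at which $m^{(2l-1)}$ or $m^{(2l)}$ differs from $m^{(0)}$ by more than $\kappa$. With probability tending to one, at most $5\eta n/\kappa^2\leq\delta n$ entries are changed. By \eqref{eq:step}, also $\tr B^{-1}\leq v'$ with probability tending to one, if $k$ is large. By the mean value theorem,
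\[
\langle h^{(2l-1)}-h^{(2l)},d_l\rangle\geq\langle d_l,(B_l-\vartheta_0)d_l\rangle.
\]
Let $\varrho^{(l)}=h^{(l)}-(X-a)m^{(l)}$ be the TAP residuals. Orthonormalizing the $d_l$ and applying Lemma \ref{lem:edge}, we get, with probability tending to one,
\[
\frac1r\sum_l\langle\varrho^{(2l-1)}-\varrho^{(2l)},d_l\rangle\geq\frac1r\sum_l\langle d_l,(B_l-\vartheta_0+a-X)d_l\rangle\geq2\eta c-o(1).
\]
Each $\sigma^{(l)}$ has law $\nu_n$. So Cauchy--Schwarz gives $2\liminf_n\|h^k-(X-a)m^k\|_\nu\geq c\sqrt{2\eta}$. The right side does not depend on $k$, which contradicts \eqref{eq:tap}.
\end{proof}

\section{Universality over the disorder}\label{sec:det}

\begin{proposition}\label{prop:univ}
Fix a schedule. The limits $e(t)$ and $C(t,s)$ exist under Assumption \ref{as:det}, and almost surely under Assumption \ref{as:haar}. They depend only on the schedule and on $\Law(\Lambda)$.
\end{proposition}

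\begin{proof}
\textbf{Step 1 (discretization).}
Fix a time step $\eta$. Define a process $\tilde\sigma$ in which, during $[k\eta,(k+1)\eta)$, spin $j$ is resampled at rate one with the frozen mean $\tilde m_j=\tanh(b(k\eta)(J\tilde\sigma_{k\eta})_j)$. For any function $f$,
\[
\frac{\d}{\d s}\E\,(P_{s,t}f)(\tilde\sigma_s)=\E\,\big(\tilde m-\bar m(\tilde\sigma_s)\big)\cdot\nabla P_{s,t}f(\tilde\sigma_s).
\]
We have $\E\|\tilde m-\bar m(\tilde\sigma_s)\|^2\leq C(\eta+|b(s)-b(k\eta)|^2+\|\Delta(J)\|_2^2)$, and $\|\Delta(J)\|_2\to0$ under either assumption. So if $|\nabla f|^2\leq C/n$, Lemma \ref{lem:gradient} gives
\[
\lim_{\eta\to0}\limsup_{n\to\infty}|\E f(\tilde\sigma_t)-\E f(\sigma_t)|=0.
\]
This applies to $f=H/n$. For the two-time function, apply the same computation first on $[s,t]$, conditionally on the past, to $f=\langle\tilde\sigma_s,\cdot\rangle$. Then apply it on $[0,s]$ to $f=\langle\sigma,P_{s,t}\,\id\rangle$. It therefore suffices to treat $\tilde\sigma$ at grid times.

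\medskip\noindent\textbf{Step 2 (reduction to message passing).}
The vectors $u_k=\tilde\sigma_{k\eta}$ satisfy
\[
u_{k+1}=(1-r_k)u_k+r_k\sign\big(\tanh(b(k\eta)Ju_k)-U_k\big),
\]
where $r_k$ and $U_k$ have independent Bernoulli$(1-e^{-\eta})$ and uniform $[-1,1]$ entries. Replace $\sign$ by a Lipschitz function that agrees with it outside $[-\kappa,\kappa]$, and add an independent $\cN(0,\kappa^2I)$ vector to each iterate. Since $U_k$ is uniform and independent of the past, a mean square error $\delta$ in one step becomes at most $C(\delta+\sqrt\delta+\kappa)$ in the next. So over a fixed number of steps the error vanishes as $\kappa\to0$, uniformly in $n$. Also, conjugating $J$ by a uniformly random signed permutation does not change the laws of the energies and overlaps.

We now use \cite[Proposition 2.7 and Theorem 2.8]{WZF}. It concerns iterations
\[
z_k=Ju_k-\sum_{l\leq k}b_{kl}u_l,\qquad u_{k+1}=f_k(z_0,\ldots,z_k,\text{side information}),
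\]
with Lipschitz coordinatewise maps $f_k$, i.i.d.\ bounded or Gaussian side information, and the deterministic Onsager coefficients $b_{kl}$ of \cite{Fan}. If the state evolution covariances are nonsingular, the empirical law of the iterates converges almost surely in Wasserstein-2. The limit is the same for orthogonally-invariant $J$ as for the signed permutation conjugate of a matrix satisfying Assumption \ref{as:det}.

Substituting $Ju_k=z_k+\sum_lb_{kl}u_l$ puts our iteration in this form. The added Gaussian noise ensures the nondegeneracy condition of \cite[Theorem 4.3]{Fan}, and hence that the covariances are nonsingular. So $\langle u_k,Ju_k\rangle$ and $\langle u_k,u_l\rangle$ have common limits in the two models. Take expectations over the side information, let $\kappa\to0$, and then let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
By Proposition \ref{prop:univ}, we may compute $e$ and $C$ from a matrix satisfying Assumption \ref{as:haar} with the same spectral law. Given any $T_j\to\infty$, choose dimensions $n_j$ so large that $T_j=o(\log n_j)$, and that the finite-dimensional quantity under consideration is within $1/j$ of its limit. We apply Theorem \ref{thm:transition} along this sequence.

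Part (a) of that theorem, applied at $u\beta$, and Lemma \ref{lem:first} give the limit of $e_T(uT)$. Parts (b) and (c) give the two statements about $C$. For the free energy bound, \eqref{eq:balance} holds for the deterministic matrix as well, and gives
\[
\liminf_n\frac1n\log\cZ_\beta\geq\log2+\beta\int_0^1e_T(uT)\,\d u.
\]
The right side tends to $\phi(\beta)$ as $T\to\infty$.

Finally, let $\beta>\beta_d$, and choose $\beta'\in(\beta_d,\beta)$ outside the exceptional set. By \eqref{eq:balance}, the value of $K_{\beta'}$ when the schedule reaches $\beta'$ is at most $\beta$ times the integral in part (c), plus $o(1)$. If that integral tended to zero along some sequence $T_j$, this would contradict Theorem \ref{thm:transition}(d).
\end{proof}

\appendix

\section{The random orthogonal model}\label{app}

\begin{proof}[Proof of Corollary \ref{cor:rom}]
Here $\cR_\Lambda(x)=(\sqrt{1+4x^2}-1)/(2x)$. So $a=R_\beta(v)$ is equivalent to $v=a/(\beta^2-a^2)$ with $a\in[0,\beta)$. This gives the formula for $q_0$, and also
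\[
A_\beta(A_\beta+1)=\beta^2,\qquad F(\beta):=\int_0^\beta\cR_\Lambda=A_\beta-\tfrac12\log(1+A_\beta).
\]
A change of variables gives $\sv(s)=e^{-s/2}\E\sech(\sqrt s\,\xi)$. Using $\cosh x\leq e^{x^2/2}$ and $\int_\R\sech=\pi$,
\[
e^{-s/2}(1+s)^{-1/2}\leq\sv(s)\leq e^{-s/2}\sqrt{\pi/(2s)}.
\]

\emph{Upper bound on $\beta_d$.} At $\beta=8.5$ we have $A>8.01$ and $\sv(6)<0.0255$. Since $R_\beta(v)\leq\beta^2v$, we get $\Psi_\beta(6)>6.1$. By continuity in $\beta$, $\beta_d<8.5$.

\emph{Lower bound on $\beta_d$.} At $\beta=6$ we have $A=5.5207\ldots$. Equation \eqref{eq:fp} reads $\sv(s)=(1-s/A)/(1+2s-s^2/A)$. So it has no positive solution if
\[
(1-s/A)\,e^{s/2}<\frac{1+2s-s^2/A}{\sqrt{1+s}}\quad\text{for }0<s\leq A.
\]
On $(0,2]$, the left side is at most $e^{0.32s}$ and the right side is at least $\sqrt{1+1.6s}$. The inequality follows by convexity from its validity at $s=2$. On $[2,A]$, the left side is at most $\frac2Ae^{A/2-1}<2.11$. The concave function $1+2s-s^2/A$ exceeds $2.11(s+5)/4$ at both endpoints, and $(s+5)/4\geq\sqrt{1+s}$. Hence $s_*(6)=0$, and $\beta_d>6$ by Lemma \ref{lem:scalar}(a).

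\emph{Free energy.} We use the second moment method, as in \cite{BS}. If $\sigma,\sigma'$ have overlap $q$, then
\[
H(\sigma)+H(\sigma')=\frac n2\big[(1+q)\,x^\top Jx+(1-q)\,x'^\top Jx'\big]
\]
for orthonormal $x,x'$. Apply \eqref{eq:spherical} twice, first conditioning on $O^\top x$ and using eigenvalue interlacing. This gives $\E\cZ_\beta^2\leq\exp(2n\phi(\beta)+n\max_{q\in[0,1]}(B(q)-I(q))+o(n))$, where
\[
B(q)=\tfrac12\big[F(\beta(1+q))+F(\beta(1-q))\big]-F(\beta),\qquad I(q)=\int_0^q\operatorname{artanh}.
\]
Since $x\cR_\Lambda(x)$ is convex, $B$ increases with $\beta$. So it suffices to prove $B\leq I$ at $\beta=9$.

From $F''(x)\leq1/(2x^2)$ we get $B(q)\leq-\frac14\log(1-q^2)$. On $[0,7/8]$, this is at most $q^2/2\leq I(q)$. On $[7/8,1]$, $B$ is convex, with $B(7/8)<0.37$ and $B(1)=\frac12F(18)-F(9)<0.64$. The tangent to the convex function $I$ at $q=0.98$ exceeds $0.39$ at $7/8$ and exceeds $0.68$ at $1$. Thus $B\leq I$.

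Since $\E\cZ_\beta=e^{n\phi(\beta)+o(n)}$, the Paley--Zygmund inequality shows that $\cZ_\beta\geq\frac12\E\cZ_\beta$ with probability $e^{-o(n)}$. The function $\frac1n\log\cZ_\beta$ is $C$-Lipschitz in $O$. So \eqref{eq:conc} and Lemma \ref{lem:first} give its almost sure convergence to $\phi(\beta)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:walsh}]
The vector $(1,1,1,-1)^{\otimes k}$ is an eigenvector of $J$ with eigenvalue $1$. So $\frac1n\log\cZ_\beta\geq\beta/2$. We have $\phi(6)=\log2+\frac12F(6)<2.99$ and $\phi'<1/2$, so $\beta/2>\phi(\beta)$ for all $\beta\geq6$. The statement about the dynamics is Theorem \ref{thm:det}(a), together with $\beta_d>6$.
\end{proof}

\end{document}
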